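\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ob}{\bar{1}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Non-spherical obstruction flat boundaries]{Bounded strictly pseudoconvex domains in $\C^2$ with obstruction flat, non-spherical boundary}
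\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cheng-Yau solution of Fefferman's equation on a bounded strictly pseudoconvex domain is smooth up to the boundary exactly when the boundary is obstruction flat. The strong Ramadanov conjecture predicts that the boundary is then locally spherical. We disprove this in $\C^2$ by constructing infinitely many inequivalent counterexamples. Their boundaries are graph manifolds, assembled from Hartogs hypersurfaces in the product of a punctured sphere and a punctured elliptic curve. We first solve the equation to infinite order in a large parameter, using a reduction to Calabi's functional, and then correct the result by Nash-Moser iteration.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^2$ be a bounded strictly pseudoconvex domain with $C^\infty$ boundary. Its complete K\"ahler-Einstein metric \cite{CY} has potential $-\log u$, where $u>0$ solves Fefferman's equation \cite{F76}
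\begin{equation}\label{eq:MA}
\det\begin{pmatrix}u&u_{\bar z^k}\\ u_{z^j}&u_{z^j\bar z^k}\end{pmatrix}=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
In terms of a defining function $\rho$, the solution has an expansion $u\sim\rho\sum_k\eta_k(\rho^3\log\rho)^k$ \cite{LM}. By work of Graham \cite{G1,G2}, the boundary value of $\eta_1$ is a multiple of a local CR invariant $\cO$, and $u\in C^\infty(\overline\Omega)$ if and only if $\cO=0$. In that case $\partial\Omega$ is called \emph{obstruction flat}. The same invariant governs the Bergman kernel $\phi\rho^{-3}+\psi\log\rho$. One has $\psi=O(\rho)$ if and only if $\cO=0$, while $\psi=O(\rho^2)$ if and only if $\partial\Omega$ is locally spherical \cite{G2}.

Locally there are many non-spherical obstruction flat hypersurfaces \cite{G1}. Whether such a hypersurface can bound a domain in $\C^2$ was asked by Curry and Ebenfelt \cite[Question 2.1]{CE1}. The assertion that it cannot is known as the \emph{strong Ramadanov conjecture}; see \cite[Conjecture 1.1]{GKLS}. It has been proved for Reinhardt domains \cite{BC,N}, for boundaries with an infinitesimal symmetry \cite{E,CE1}, and for real ellipsoids \cite{GKLS}. Our starting point is the theorem of Curry and Ebenfelt \cite{CE2} that it holds whenever some holomorphic vector field is approximately tangent to the boundary, and hence on a large $C^1$ neighborhood of the ball. The sphere is also rigid among abstract CR structures \cite{CE3}. Non-spherical compact examples are known in complex manifolds of higher dimension \cite{EXX}.

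We show that the conjecture is false in $\C^2$.

\begin{theorem}\label{thm:main}
There are infinitely many pairwise non-biholomorphic bounded strictly pseudoconvex domains in $\C^2$ whose boundaries are $C^\infty$, connected, obstruction flat, and not locally spherical.
\end{theorem}

By Graham's results this has the following consequence.

\begin{corollary}
There are bounded strictly pseudoconvex domains in $\C^2$ with smooth non-spherical boundary for which the solution of \eqref{eq:MA} is smooth up to the boundary. The log coefficient $\psi$ of their Bergman kernel vanishes on the boundary, but not to second order.
\end{corollary}

\begin{remark}
The hypothesis on vector fields in \cite{CE2} therefore cannot be dropped. Our domains are not diffeomorphic to the ball, and we do not settle the problem for topologically trivial domains.
\end{remark}

Theorem \ref{thm:main} will follow from a more precise statement. Let $U$ be the Riemann sphere with the cube roots of unity removed.

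\begin{theorem}\label{thm:product}
For every sufficiently large integer $n$ there are an elliptic curve $E$, a point $o\in E$, and a smoothly bounded strictly pseudoconvex domain $\Omega_n\Subset U\times(E\setminus\{o\})$ whose boundary is obstruction flat and not locally spherical. The boundary is a connected graph manifold made of twelve circle bundles over pairs of pants. The fibers of adjacent pieces have intersection numbers $1$, $n-1$, $n$ and $2n-1$.
\end{theorem}

Each of the twelve pieces is very nearly circle invariant and nearly spherical. The circle actions do not match, which is how the examples escape the results of \cite{CE1,CE2}. The energy of the necks between the pieces decreases like $L^{-2}$ as their length $L$ grows. On the other hand, the joints with winding numbers $n$ and $n-1$ cannot both sit in their spherical position, and this costs an energy of order $L^2/n^3$. The two effects balance when $L$ is of order $n^{3/4}$.

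The reduction of the circle invariant problem to a K\"ahler metric on a surface is taken from \cite{BE,E}, and the use of a momentum profile from Calabi \cite{Ca}. The linearization of Cartan's tensor is due to Ch\^eng and Lee \cite{CL1}. Balancing finitely many parameters is in the spirit of Kapouleas \cite{Ka}. The strategy of combining an all-order approximation with a polynomial bound on an inverse is familiar from adiabatic constructions such as \cite{Fi}.

\subsection{Outline of the Paper}
Section \ref{sec:CR} contains the local formulae. In Section \ref{sec:approx} we construct a hypersurface that is obstruction flat up to an error $O(n^{-\infty})$. In Section \ref{sec:sections} we determine the approximate kernels of the linear operators involved. Section \ref{sec:linear} turns this information into estimates that are polynomial in $n$. The theorems are proved in Section \ref{sec:proofs}.

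\section{Strictly pseudoconvex CR $3$-manifolds}\label{sec:CR}

We use the pseudohermitian conventions of \cite{CE2}, in a frame with $h_{1\ob}=1$. Thus $R$ is the scalar curvature, $A_{11}$ the torsion, $T$ the Reeb field, and $Q=Q_{11}$ Cartan's tensor. Put
\[
D=\nabla_1\nabla_1+iA_{11},\qquad \Box=-\nabla_1\nabla_{\ob}.
\]
The obstruction $\cO=\frac13D^*Q$ is real.

\subsection{Deformations}
An infinitesimal deformation $Z_1+\epsilon\varphi Z_{\ob}$ on a fixed contact manifold is given by a tensor $\varphi=\varphi_{11}$. Contact vector fields give $\varphi=iDf$ with $f$ real. A normal displacement $v$ of an embedded hypersurface, suitably normalized, gives $\varphi=Dv$ \cite[Lemma 4.5]{CE1}. The first variation of the Burns-Epstein invariant is a nonzero constant multiple of $\re\langle Q,\varphi\rangle$ \cite{BE,CL1}. This $L^2$ pairing does not depend on the contact form.

\begin{lemma}\label{lem:prolong}
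Let $M$ be a strictly pseudoconvex hypersurface in a complex surface $\cX$ with canonical bundle $K$.
\begin{itemize}
\item[(i)] The sections of $T^{1,0}\cX|_M$ whose $\db_b$ is proportional to $Z_1$ are those of the form $\bar vT+i(\nabla^1\bar v)Z_1$. Their $\db_b$ is $i\,\overline{Dv}\,Z_1\otimes\theta^{\ob}$.
\item[(ii)] Each tensor $Y=Y_{11}$ is the $\theta^1$-component of a unique section $X_Y$ of $\Omega^1\otimes K$ along $M$ such that $\db_bX_Y$ has no $\theta^1$-component. The remaining component of $\db_bX_Y$ is a nonzero constant multiple of $D^*Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the computation in the proof of \cite[Lemma 3.2]{CE2}. Part (ii) is its transpose under integration over $M$. The $\theta$-component of $X_Y$ is a constant multiple of $\nabla^1Y$.
\end{proof}

Write the linearization of $Q$ as $B\varphi+B'\bar\varphi$, with $B$ and $B'$ complex linear.

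\begin{lemma}\label{lem:B}
\textup{(i)} The variation of $\cO$ under a normal displacement $v$ is $\frac23D^*BDv$, plus terms of order at most two in $v$ whose coefficients are linear in $\cO$ and its derivatives.

\textup{(ii)} If $A_{11}=0$ and $R$ is constant, then
\begin{equation}\label{eq:B}
6B=(\Box+2i\nabla_0+R)(\Box+3i\nabla_0).
\end{equation}
In general there are additional terms of lower Heisenberg order, each containing $A_{11}$, $\nabla R$ or one of their derivatives.
\end{lemma}

\begin{proof}
(i) The operator $\bar D$ is given by the Lie derivative of $Z_{\ob}$ along complex contact fields, modulo $Z_{\ob}$. Hence $\bar D$ and its transpose $D^*$ depend on $Z_{\ob}$ but not on $Z_1$, and their variations are antilinear in $\varphi$. Since $\cO$ is real, its variation is therefore $\frac23\re D^*B\varphi$. Taking $\varphi=iDv$ shows that $\im D^*BDv$ is a Lie derivative of $\cO$, and (i) follows.

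(ii) The natural operator $B'$ has weight four and maps tensors of type $\ob\ob$ to tensors of type $11$. When $A_{11}=0$ it must be a constant multiple of $\nabla_1^4$, and the constant is $\frac16$ (\cite{CL1}; see also \cite[Section 4]{CE3}). If $R$ is constant as well, then $Q=0$, so contact invariance gives $6B\nabla_1^2=\nabla_1^4\nabla_{\ob}^2$. On tensors with $s$ net lower indices $1$ we have $[\nabla_1,\nabla_{\ob}]=\gamma_s:=-i\nabla_0-sR$. Commuting derivatives gives
\[
\nabla_1^4\nabla_{\ob}^2=(-\Box+\gamma_0+\gamma_1)(-\Box+\gamma_{-1}+\gamma_0+\gamma_1)\nabla_1^2,
\]
which is \eqref{eq:B}. The last assertion follows from naturality.
\end{proof}

\subsection{Hartogs hypersurfaces}
Consider $\log|w|^2+u(\xi)=0$ with $\omega=i\partial\db u>0$. The contact form $\im\partial(\log|w|^2+u)$ has no torsion, and its Reeb field rotates $w$. With $\Delta f=f_{\xi\bar\xi}/u_{\xi\bar\xi}$ we have
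\begin{equation}\label{eq:hartogs}
R=-\Delta\log u_{\xi\bar\xi},\qquad Q=-\tfrac16\nabla_1^2R,\qquad \cO=-\tfrac1{36}\Delta(2\Delta R+R^2).
\end{equation}
A compactly supported variation $f$ of $u$ changes $R$ by $-\Delta^2f-R\Delta f$. It therefore changes Calabi's functional $\int R^2\omega$ by $12\re\int Q\,\overline{Df}\,\omega$.

Suppose that $u$ depends only on $t=-\log|\xi|^2$. Put $\tau=u_t$ and regard $\Phi=u_{tt}$ as a function of $\tau$. Then
\begin{equation}\label{eq:momentum}
\omega=|d\tau\,d\arg\xi|,\qquad R=-\Phi'',\qquad Q=\tfrac16\Phi\Phi''''.
\end{equation}
If $f=f(t)$, the variation of $\Phi$ at fixed $\tau$ is $f_{tt}-\Phi'f_t=\Phi\,Df$.

\section{Existence of approximately obstruction flat hypersurfaces}\label{sec:approx}

\subsection{The ambient surface}
Let $\varpi=e^{2\pi i/3}$ and $(n_0,n_1,n_2)=(n,n-1,1-2n)$, with indices modulo $3$. For $\ell>0$ put
\[
g(x)=e^{-\ell/2}\prod_{k=0}^2(\varpi^kx-\varpi^{-k})^{-n_k},\qquad g_j(x)=g(\varpi^{-j}x).
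\]
These functions have no zeros or poles on $U$ and are real on the unit circle. Their product $g_0g_1g_2$ is the constant $q=e^{-3\ell/2}$. On $U\times\C^*$, with coordinates $(x,y_0)$, define $y_j$ for $j\in\Z$ by $y_{j+1}=y_j/g_j$. Let $E=\C^*/q^\Z$, with origin $o$, and let
\[
\cX_\ell\subset U\times(E\setminus\{o\})
\]
be the complement in $U\times E$ of the three sections $y_j=1$. The group $\Gamma=\Z_3\times\Z_2$ acts on $\cX_\ell$. One generator covers $x\mapsto\varpi x$ and pulls $y_{j+1}$ back to $y_j$. The other is the antiholomorphic map $(x,y_j)\mapsto(1/\bar x,\bar y_j)$.

\begin{lemma}\label{lem:embed}
Every relatively compact open subset of $U\times(E\setminus\{o\})$ embeds holomorphically in $\C^2$. The embedding can be chosen to depend smoothly on $\ell$.
\end{lemma}

\begin{proof}
Realize $E\setminus\{o\}$ as a smooth cubic $\{P=0\}\subset\C^2$, and choose a polynomial vector field $\nu$ with $dP(\nu)=1$ along it. For small $\epsilon$, the map $(x,p)\mapsto p+\epsilon\,\nu(p)/(x-1)$ is injective and locally biholomorphic near a given compact set.
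\end{proof}

Where the $g_j$ are small, the fiber of $\cX_\ell\to U$ is a cycle of three copies of $F=\C\setminus\{0,1\}$, with coordinates $y_j$, joined by long annuli. Put $\zeta_k=3^{-1/2}\log(x/\varpi^k)$ near $x=\varpi^k$, and $\sigma_j=\log y_j$ near $y_j=1$. Our hypersurface will consist of twelve Hartogs \emph{pieces}:
\begin{itemize}
\item nine vertical pieces $V_{k,j}$, with base $F\ni y_j$ and $w=1/\zeta_k$;
\item three horizontal pieces $H_j$, with base $U$ and $w=1/\sigma_j$.
\end{itemize}
The \emph{type} of $V_{k,j}$ is $k-j\in\{0,1,2\}$, and the type of $H_j$ is $H$. Pieces of the same type $i$ are equivalent under $\Gamma$ and have the same potential $u_i$.

On each end of a base we use $t=-\log|\xi|^2$, where $\xi$ is the appropriate one of $\sigma_j$, $y_j$, $1/y_j$, $\zeta_k$. Two pieces are joined along an \emph{edge}. This is a Reinhardt hypersurface, so it is described by a convex curve. A tilde will denote the data of the piece on the other side of an edge.

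The piece $V_{k,j}$ is joined to $H_j$ by a \emph{neck}, on which $\tilde t=-u(t)$ and $t=-\tilde u(\tilde t)$. It is joined to $V_{k,j+1}$ by an edge $e$ with winding number $n_e=n_{k-j}$, on which
\begin{equation}\label{eq:node}
u(t)=\tilde u(\tilde t),\qquad t+\tilde t=-\log|g_j|^2=\ell+n_eu .
\end{equation}
We call this edge \emph{short} if $n_e>0$ and \emph{long} if $n_e<0$. In \eqref{eq:node} we have replaced $g_j$ by its leading monomial in $\zeta_k$. The error will be $O(\exp(-cn^{3/4}))$. It is absorbed by a cutoff, and we do not mention it again.

Put $\lambda=\tau$ on necks and $\lambda=1-n_e\tau$ on the other edges, and let $\alpha=\lambda'/\lambda$. In all cases
\begin{equation}\label{eq:frames}
d\tilde t=-\lambda\,dt,\quad d\tilde\tau=-\lambda^{-2}d\tau,\quad\tilde\Phi=\lambda^{-3}\Phi,\quad
\tilde R=-\lambda(\Phi''-4\alpha\Phi'+6\alpha^2\Phi).
\end{equation}

\subsection{A family of hypersurfaces}
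The parameters are $\ell$, three slopes $\tau_0,\tau_1,\tau_2$ near $3$, and a length $L=\Lambda n^{3/4}$, where $\Lambda$ ranges over a compact subinterval of $(0,\infty)$. Put
\[
m=\tau_0^{-1}+\tau_1^{-1}+\tau_2^{-1}-1,\qquad a_i=\tau_i^{-1}\ \ (i=0,1,2),\qquad a_H=(1+m)^{-1}.
\]
Assign a slope $\tau_e$ to each end $e$ of each base. On a vertical piece of type $i$ it is $\tau_i$ at the neck and $0$ at the other ends. On a horizontal piece it is $1/\tau_i$ at the neck leading to type $i$. Thus $a\sum_e\tau_e=1$ on each piece.

Consequently the complete metric with $R=-1$ on the base has a potential $P_i$ such that
\[
P_i=a_i\tau_et-2\log t+l_e+O(1/t)
\]
on each end. (Take the logarithm of its density with respect to a flat metric with cone angles $2\pi a_i\tau_e$.) On vertical pieces the symmetry $y\mapsto1/y$ lets us normalize $l_e=0$ at both $0$ and $\infty$. We cut off the exponentially small part of $P_i$ that depends on $\arg\xi$, so that it vanishes for $t\ge n^{1/8}$.

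Define
\[
u_i^0=-h_i+P_i/a_i+\sum_e\chi(t)\,k_e(t),
\]
where $\chi$ is a fixed cutoff equal to $1$ for large $t$. The heights $h_i$ and the corrections $k_e$ are as follows.

\emph{Necks.} Let $T_e=L$ on the vertical side and $T_e=\tau_iL$ on the horizontal side. Put
\begin{equation}\label{eq:collar}
k_e=-\frac2a\log\frac{\sin(\pi t/T_e)}{\pi t/T_e},
\end{equation}
which turns the cusp into a hyperbolic collar. Up to $O(1/L)$, the curves defined by the two sides near the middle of the neck are
\[
t+\frac{\tilde t}{\tau_i}=C+2\log\sin\frac{\pi t}{L}\qquad\text{and}\qquad
t+\frac{\tilde t}{\tau_i}=\tilde C+\frac2{a_H}\log\sin\frac{\pi\tilde t}{\tau_iL}.
\]
We set $h_H=L$ and choose $h_i=\tau_iL+O(\log n)$ so that $C=\tilde C$.

\emph{Long edges.} Let $T_e=\ell+|n_e|h_1$, which will be of order $n^{7/4}$. Let $k_e$ be \eqref{eq:collar} plus $\delta\,t/T_e$, where $\delta=h-\tilde h+(2/a-2/\tilde a)\log(T_e/\pi)$. The linear term makes the heights of the two curves match.

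\emph{Short edges.} Put $\vartheta_e=\tilde a/(2n_e)$ and
\[
k_e=\frac t{n_e}-\frac2a\log\frac{1-e^{-\vartheta_et}}{\vartheta_et}.
\]
The model here is the spherical edge
\begin{equation}\label{eq:sphere}
e^{-\vartheta_et}+e^{-\tilde\vartheta_e\tilde t}=1,\qquad\text{with profile}\qquad
\Phi_0=\frac{\tilde a\lambda+a\lambda^2}{2n_e^2}.
\end{equation}
It has $R=-a$ and $\tilde R=-\tilde a$. By \eqref{eq:node}, the potential of \eqref{eq:sphere} is $u_i^0+d_e+O(1/t)$, where
\[
d_e=h_i-\ell/n_e-(2/a_i)\log\vartheta_e .
\]

Up to symmetry there are four such offsets. Let $d_1,d_2$ be those of type $0$, with $n_e=n$ and $n_e=n-1$ respectively. Let $d_3,d_4$ be those of types $1$ and $2$. To leading order $d_3-d_2=(\tau_1-\tau_0)L$ and $d_4-d_1=(\tau_2-\tau_0)L$. So we may use $p=(m,d_1,d_3,d_4,\Lambda)$ as parameters, and $\tau_i=3/(1+m)+O(|d|/L)$. We shall only need $m=O(n^{-3/4})$ and $d=O(n^{-1/4})$. Then $\ell=(3+o(1))nL$, and
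\begin{equation}\label{eq:lever}
d_1-d_2=\frac{\ell}{n(n-1)}+2\tau_0\log\frac{n\,\tau_2}{(n-1)\tau_1}=(3\Lambda+o(1))\,n^{-1/4}.
\end{equation}

The \emph{band} of an edge is its middle part, $\frac13\le t/T_e\le\frac23$ or $\frac13\le e^{-\vartheta_et}\le\frac23$. We interpolate between the two curves on the band, and call the center of the band the \emph{cut}.

Gluing the bases along the cuts gives a closed surface $\Sigma$. We equip it with the metric $a_i\omega_i$, smoothed on the bands. The circle at position $t$ has length comparable to $1/t$, and local universal covers have uniformly bounded geometry. The surfaces for different $p$ are identified by stretching $t$ at a bounded distance from the bands.

Let $v\in H^4(\Sigma)$ be real and $\Gamma$-invariant, and rotation invariant where $t\ge\sqrt n$. Suppose also that $v$ has mean zero on each base, with respect to a fixed smooth weight of compact support. Define $M(p,v)$ by adding $v/a_i$ to the potentials. On a band we displace the curve by $v$ in a direction interpolating between the two fiber directions.

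\begin{lemma}\label{lem:domain}
If $n$ is large and $v$ is small in $C^2$, then $M(p,v)$ is embedded in $\cX_\ell$ and bounds a relatively compact strictly pseudoconvex domain.
\end{lemma}

\begin{proof}
The domain is obtained from the charts $(x,y_j)$ by cutting off the regions where $\log|w|^2+u\ge0$. We must check that it injects into $U\times E$ and avoids the three sections. Put $s=-\log|\zeta_k|^2$. Up to small errors, the short edges reach the height $s=\ell/n-12\log2$. Up to this height all three annuli of the fiber have length $t+\tilde t\ge cn$, and the claim is clear.

Above this height the domain meets only the long annulus, where $s\le\ell/n+6\log(t/6n)$ up to a small error. The other two lengths $\ell-n_es$ may now be negative. This moves the sections into the long annulus, but only by
\[
12n\log(t/6n)\le(2/e)\,t,
\]
up to a small multiple of $n$. The same holds at the other end, with $\tilde t$ in place of $t$. Since $2/e<1$, the fiber of the domain is an annulus lying strictly between consecutive sections.
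\end{proof}

\subsection{The energy}
Put $\mathfrak b(\Phi,\Phi')=-4\alpha(\Phi'^2-3\alpha\Phi\Phi'+3\alpha^2\Phi^2)$ and
\[
\cE=\sum_{\text{pieces}}\frac1{2\pi}\int R^2\omega+\sum_{\text{cuts}}\mathfrak b(\Phi,\Phi'),
\]
each integral being taken up to the cuts. On short edges $\alpha<0$, so the form $\mathfrak b$ is positive definite there.

Let $\cR$ consist of the functions $R+a_i$ on the pieces, together with the values of $\Psi=\Phi-\Phi_0$ and $\Psi'$ at the short cuts. Its norm is defined by
\[
\|\cR\|^2=\sum_{\text{pieces}}\frac1{2\pi}\int(R+a_i)^2\omega+\sum_{\text{short cuts}}\mathfrak b(\Psi,\Psi').
\]

\begin{lemma}\label{lem:energy}
\textup{(i)} The first variation of $\cE$ is a nonzero constant multiple of $\re\langle Q,\varphi\rangle$. This includes variations of $\ell$.

\textup{(ii)} For a constant $C_n$,
\[
\cE=C_n+\frac{3m^2}{1+m}+\|\cR\|^2+\frac{m}{n}W_0+\frac{m}{L}W_1+\frac{W_2}{L^2}+\frac{W_3}{nL}+\frac{W_4}{n^{5/2}} .
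\]
The $W_k$ are smooth functions with uniformly bounded derivatives. The functions $W_0,W_3$ depend only on $p$. The functions $W_1,W_2$ depend also on the $3$-jets of $v$ at the cuts of the necks, and $W_4$ on those at the long cuts. As $n\to\infty$ and these jets tend to zero, $W_1\to0$ and $W_2\to36\pi^2$.
\end{lemma}

\begin{proof}
(i) Since $\alpha'=-\alpha^2$, we have
\[
(\Phi''-4\alpha\Phi'+6\alpha^2\Phi)^2-\Phi''^2=\frac{d}{d\tau}\mathfrak b(\Phi,\Phi').
\]
By \eqref{eq:frames}, $\cE$ is therefore independent of the position of the cuts. Any variation is a sum of compactly supported variations of the $u_i$ and compactly supported variations $\dot\Phi$ of the profiles of the edges. The first kind was treated after \eqref{eq:hartogs}. The second kind changes $\cE$ by $2\int\Phi''''\dot\Phi\,d\tau$, and \eqref{eq:momentum} applies.

(ii) On each piece, the theorems of Stokes and Gauss-Bonnet give $\frac1{2\pi}\int\omega=\sum\tau$ and $\frac1{2\pi}\int R\,\omega=-1-\sum\Phi'$, with sums over its three cuts. Hence
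\begin{gather*}
\cE=\sum_{\text{pieces}}\Big(\frac1{2\pi}\int(R+a_i)^2\omega+2a_i\Big)+\sum_{\text{cuts}}\beta,\\
\beta=-a^2\tau-\tilde a^2\tilde\tau+2\Big(a-\frac{\tilde a}\lambda\Big)\Phi'+\frac{6\tilde a\alpha}\lambda\Phi+\mathfrak b(\Phi,\Phi').
\end{gather*}

At a short cut, $\beta$ is a quadratic polynomial in $(\Phi,\Phi')$ whose gradient vanishes at $(\Phi_0,\Phi_0')$. Evaluating it there gives
\[
\beta=\mathfrak b(\Psi,\Psi')-(a^2+a\tilde a+\tilde a^2)/n_e .
\]
The last term contributes to $C_n$, $W_0$ and $W_3$.

At a long cut, $\tau$ and $\Phi'$ are $O(n^{-7/4})$, while $\Phi=O(n^{-7/2})$, $\alpha=O(n)$ and $a-\tilde a=O(1/L)$. Since $\tilde\tau=-\tau/\lambda$, we get $\beta=O(n^{-5/2})$.

At the cut of a neck, $\tau-\tau_i$ and $\Phi'$ are $L^{-1}$ times smooth functions that tend to zero in the stated limit. Moreover $L^2\Phi\to6\pi^2$ and $a-\tilde a/\tau_i=O(m)$. The leading terms $-a^2\tau_i-\tilde a^2/\tau_i$, together with $\sum2a_i$, add up to
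\[
3\Big(1+m+\frac1{1+m}\Big)=6+\frac{3m^2}{1+m}.
\]
The rest has the form $mW_1/L+W_2/L^2$. In the limit only $6\tilde a\alpha\Phi/\lambda$ contributes to $W_2$, and it gives $4\pi^2$ for each of the nine necks.
\end{proof}

Let $\cA(d,v)$ be the linearization of $\cR$ in $v$ and in the offsets on the short bands, at $\tau_i=3$, $d=0$, $v=0$. Since $\cR$ is local, we may treat the four offsets as independent here.

\begin{lemma}\label{lem:coercive}
Uniformly in $n$, $\|\cA(d,v)\|^2$ is comparable to $|d|^2/n+\|v\|_{H^4}^2$.
\end{lemma}

\begin{proof}
A short band has area of order $1/n$, and $\mathfrak b(\Psi,\Psi')$ is comparable to $n^3\Psi^2+n\Psi'^2$. This gives the upper bound. For the lower bound, normalize $|d|^2/n+\|v\|^2_{H^4}=1$ and put $\epsilon=\|\cA(d,v)\|+o(1)$.

Cut $\Sigma$ open along the short cuts. Let $f$ be the variation of $a_i(u_i-u_i^0)$ on the short bands, and let $f=v$ elsewhere. Across necks and long edges, the two metrics $a_i\omega_i$ and the two normal displacements agree up to $o(1)$. The formula for the variation of $R$ therefore gives
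\[
\|(\Delta-1)\Delta f\|\le C\epsilon,
\]
where $\Delta$ now refers to $a_i\omega_i$. At a short cut, by \eqref{eq:momentum},
\[
\dot\Psi=\Phi_0\Delta f-\Phi_0'f_t/a,\qquad\dot\Psi'=(\Delta f)_t-f_t .
\]
Eliminating $f_t$, we control $(\Delta f)_t-(a\Phi_0/\Phi_0')\Delta f$. Since $\Phi_0'<0$ and $\partial_t$ points outward, this is a Robin condition for $\Delta f$ with the coercive sign. Integration by parts gives $\|\Delta f\|_{H^2}\le C\epsilon$, and then $\sqrt n\,|f_t|\le C\epsilon$ at the short cuts.

Along each end the area element decays exponentially with the distance, up to the cut. Also $f$ has weighted mean zero on each base. Hardy's inequality thus gives $\|f\|\le C\|\nabla f\|$, and the estimate for the Neumann problem yields $\|f\|_{H^4}\le C\epsilon$.

It remains to bound $d$. On a short band, $f-ad_e$ and $\tilde f-\tilde a\tilde d_e$ describe the same displacement of the curve \eqref{eq:sphere} in the two frames. Hence $f-ad_e=\lambda(\tilde f-\tilde a\tilde d_e)$. Differentiate this at the cut, where $|\lambda_t|$ is comparable to $1/n$. We obtain $|f-ad_e|\le C\sqrt n\,\epsilon$ there. So $|d|\le C\sqrt n\,\epsilon$, and finally $\|v\|_{H^4}\le C\epsilon$.
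\end{proof}

\subsection{Solving the reduced problem}

\begin{definition}
We measure $C^k$ norms in the coordinates $x,y_j$ on compact parts, and in logarithmic coordinates and frames on the ends. Consider a family indexed by a sequence $n\to\infty$. It is \emph{moderate} if each of its $C^k$ norms is bounded by a power of $n$. It is \emph{negligible}, written $\equiv0$, if each of them is $O(n^{-N})$ for all $N$.
\end{definition}

By interpolation, a moderate family that is negligible in $L^2$ is negligible.

Given $M=M(p,v)$, we parametrize nearby hypersurfaces by pairs $z=(f,\eta)$. First change $\ell$ to $\ell+\eta$, keeping $\tau_i$, $L$ and $v$ fixed. Then take the normal graph of a real $\Gamma$-invariant function $f$ on $M$. Call the result $M_z$, and let $\Omega_z$ be the domain it bounds. Let $\kappa$ be the deformation tensor of $\partial_\eta$, and put
\[
S_z(f,\eta)=Df+\eta\kappa,\qquad G(z)=S_z^*Q,\qquad \mathcal H_z=G'(z).
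\]
In $S_z$ we allow complex $f$, on which the antiholomorphic elements of $\Gamma$ act with conjugation. Adjoints refer to real inner products, and on pairs $(f,\eta)$ we use a fixed one. Up to a positive factor in the first component, which we suppress,
\[
G=(3\cO,\ \re\langle Q,\kappa\rangle).
\]
Since $G$ is a multiple of the gradient of the Burns-Epstein invariant, $\mathcal H_z$ is symmetric.

\begin{proposition}\label{prop:approx}
For large $n$ there is a smooth hypersurface $M=M(p,v)$ with the following properties.
\begin{itemize}
\item[(a)] We have $\tau_i=3+O(1/L)$ and $d\to0$, and $v\to0$ in every $C^k(\Sigma)$. The potentials are rotation invariant where $t\ge n^{1/3}$.
\item[(b)] $G(0)\equiv0$.
\item[(c)] Suppose that $\dot z=(f,\eta)$ is real, moderate and $\Gamma$-invariant, and that $f$ is invariant under the circle action on each piece. If $\mathcal H_0\dot z\equiv0$, then $\dot z\equiv0$.
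\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: scaling.} Let $\varrho$ be a weight equal to $(T_e\sin(\pi t/T_e))^{1/4}$ on long edges and to $1$ away from them. Put
\[
N_\pm^2=m^2+|d|^2/n+\|\varrho^{\pm1}v\|^2_{H^4},\qquad\epsilon=n^{-3/4}.
\]
On a unit ball of a local universal cover at position $t$, the $H^4$ norm of $v$ is at most $Ct^{1/2}\varrho^{-1}N_+\le C\sqrt n\,N_+$. On such balls $\cR$ is a uniformly smooth function of $(p,v)$ with values in $L^2$.

By construction, $\cR(p,0)$ has the following pointwise sizes, together with its derivatives in $\Lambda$. It is $O(1/n)$ outside the bands, apart from terms $O(t/T_e^2)$ on necks and long edges. It is $O(|m|+L^{-1}\log n)$ on the bands of necks and long edges, and $O(|d|+1/n)$ on short bands. The bands of the necks have area of order $1/L$. Hence, on sets $N_+\le C\epsilon$,
\[
\|\varrho(\cR-\cA(d,v))\|=o(\epsilon)+O(\sqrt n\,\epsilon^2)=o(\epsilon).
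\]
Lemma \ref{lem:energy} and \eqref{eq:lever} now give
\begin{equation}\label{eq:scaled}
\frac{\cE-C_n}{\epsilon^2}=\frac{3m^2+\|\cA(d,v)\|^2}{\epsilon^2}+\frac{36\pi^2}{\Lambda^2}+o(1),\qquad d_2=d_1-3\Lambda n^{-1/4}.
\end{equation}
Regard this as a function of $\Lambda$ and $\mathbf x=(m,d_1,d_3,d_4,v)/\epsilon$. The same bounds show that the error is $o(1)$ with all derivatives. They also show that its $\mathbf x$-gradient is $o(1)$, with all derivatives, in the norm dual to $N_-$.

\emph{Step 2: the critical point.} By Lemma \ref{lem:coercive}, the $\mathbf x$-Hessian of the quadratic term is uniformly invertible in the unweighted norms. It is also uniformly invertible from $N_+$ to the dual of $N_-$. Indeed, on a long edge it is a multiple of $\Delta^2(\Delta-1)^2$ up to $o(1)$. On a hyperbolic cylinder the Laplace-Beltrami operator has spectrum in $[\frac14,\infty)$, and $|\nabla\log\varrho|\le\frac14<\frac12$. So each factor is invertible on the weighted spaces. Apply this after a cutoff at bounded $t$, and control the commutator by the unweighted estimate.

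The implicit function theorem now gives a critical point $\mathbf x(\Lambda)$, with bounded derivatives in $\Lambda$. The critical value is
\[
e_n\Lambda^2+36\pi^2\Lambda^{-2}+o(1),
\]
where $e_n$ is the minimum of $n\|\cA(d,v)\|^2$ subject to $d_1-d_2=3$. By Lemma \ref{lem:coercive}, $e_n$ lies between two positive constants.

Up to $o(1)$, the number $e_n$ is independent of $\Lambda$. To see this, note that each short edge contains about $\log n$ disjoint annuli of unit width on each side. Cut off a minimizer on annuli where its norm is $o(1)$ times the total. This gives an almost minimizer supported in the short edges, where $\cA$ does not depend on $\Lambda$.

By interpolation, the error in the critical value is $o(1)$ in $C^2$. The critical value therefore has a nondegenerate minimum near $\Lambda=(36\pi^2/e_n)^{1/4}$. We obtain a critical point of $\cE$ with $N_+=O(\epsilon)$, at which the inverse of the Hessian is bounded by a power of $n$.

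\emph{Step 3: regularity.} The local $H^4$ norms of $v$ are $O(n^{-1/4})$. Away from the circles $t=\sqrt n$, the Euler-Lagrange equation is the elliptic equation given by \eqref{eq:hartogs}, with smooth Lagrange multipliers. So $v$ is smooth there and small in every $C^k$. The map from $(\tau_0,\tau_1,\tau_2,L)$ to the means of the four potentials is locally invertible, with polynomial bounds. Hence the multipliers vanish, and $\cO=0$ away from those circles.

Let $\bar v$ be the mean of $v$ over the circles $t=\mathrm{const}$. Where $t\ge n^{1/8}$, both $v$ and $\bar v$ are stationary for admissible variations with mean zero on each circle. Subtract the two equations and test with $\chi^8(v-\bar v)$, where $\chi$ rises from $0$ to $1$ over a unit distance. The leading term is coercive. All other terms gain a factor $n^{-c}$, because $v$ is small and the circles have length $O(n^{-1/8})$. Thus the norm of $v-\bar v$ drops by a factor $n^{-c}$ per unit distance, and is negligible for $t\ge n^{1/4}$.

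Using a cutoff, replace $v$ by $\bar v$ for $t\ge n^{1/3}$. Near $t=\sqrt n$, the function $\bar v$ satisfies the ordinary differential equation $\cO=0$ up to an error that is negligible in $H^{-4}$. Replace it there by a negligibly close exact solution. Now (a) holds, and (b) follows from Lemma \ref{lem:energy}(i).

In (c), the same decay argument shows that $f$ is rotation invariant for $t\ge\sqrt n$, up to a negligible error. So $\dot z$ is tangent to our family up to such an error, and the bound on the inverse Hessian applies.
\end{proof}

\section{Approximate CR sections}\label{sec:sections}

From now on $M=\partial\Omega$ is the hypersurface of Proposition \ref{prop:approx}. A section along $M$ is \emph{approximately CR} if it is moderate and its $\db_b$ is negligible.

\subsection{Fourier modes}
Let $\theta_i$ be the contact form of a piece and $e_i$ its Reeb field. Put $c_i=\tau_i$ on vertical pieces and $c_H=1$. Outside the bands let $\theta=\theta_i/c_i$.

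On a band we have $\tilde\theta=\theta_i/\lambda$, and we put $\theta=\theta_i/h(\lambda)$. Here $h$ is a convex smoothing of $\max(c,\tilde c\lambda)$ on necks and long edges, and a concave smoothing of $\min(c,\tilde c\lambda)$ on short edges. The Reeb field is
\[
T=(h-\lambda h')\,e+h'\,\tilde e .
\]
Its coefficients are nonnegative, and their sum is bounded below. The structure $\theta$ has bounded geometry on local covers. Outside the short bands, $R=-1+o(1)$ and $A_{11}=o(1)$, with all derivatives.

On an edge, a character of the torus has weights $(k,\tilde k)$ for $e$ and $\tilde e$. We call it \emph{mixed} if it is nontrivial and $k\tilde k\le0$.

\begin{lemma}\label{lem:modes}
Let $P$ be one of $D$, $D^*$, $D^*BD$. Suppose that $f$ is moderate and that $Pf$ is circle invariant on each piece, up to a negligible error. Then $f\equiv f_-+f_0+f_+$, where the summands contain only negative, zero and positive modes respectively on each piece, and no mixed modes on the bands. Moreover $Pf_\pm\equiv0$.
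\end{lemma}

\begin{proof}
On a band, the horizontal direction tangent to the torus is $\lambda e-\tilde e$. This vector has length of order $1/L$ on necks and long edges, and of order $1$ on short edges. A mixed character therefore has horizontal frequency at least $cL(|k|+|\tilde k|)$ in the first case. In the second case the frequency is at least $c(|k|+|\tilde k|)\ge cn_e$, because $k-\tilde k$ is a nonzero multiple of $n_e$.

The frequency along $T$ is $O(|k|+|\tilde k|)$. So $P$ is uniformly elliptic on mixed characters, at frequencies at least $cL$. Interior estimates on slightly larger bands show that the mixed part of $f$ is negligible. After we remove it, the decompositions on adjacent pieces agree.
\end{proof}

The bundle $\Omega^1$ is an extension of the relative canonical bundle $K_F$ by $K_U$. Hence $\Omega^1\otimes K$ and the tangent bundle are extensions of the line bundles
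\begin{equation}\label{eq:lines}
K_U^2K_F,\quad K_UK_F^2\qquad\text{and}\qquad K_U^{-1},\quad K_F^{-1}
\end{equation}
respectively. In logarithmic frames these have degree $2$, $1$ or $-1$ on each base.

\begin{lemma}\label{lem:mero}
Fix $k\ge0$. Let $f(\xi)w^{-k}$ be an approximately CR section of one of the bundles \eqref{eq:lines}, defined on a piece and somewhat beyond its bands. Up to a negligible change of the section, $f$ is meromorphic. In logarithmic frames it vanishes to order at least $k\tau_e^0$ at each end, where $\tau_e^0\in\{3,0,\frac13\}$ is the limit of $\tau_e$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:approx}(a), $u=-h_i+\tau^0_et+O(\log n)$ on each end. After multiplying $f$ by a constant, we may therefore take the norm of the section to be $|f|e^{k\tau_e^0t/2}$, up to powers of $n$.

The Fourier coefficients of $f$ satisfy $(\partial_t+l/2)f_l\equiv0$ in this norm. Those with $l<k\tau^0_e$ are negligible, as we see by integrating backward from beyond the band. Integrating forward, we may replace the others by monomials. Then $\db f$ is negligible and supported in a fixed compact set. It can be removed because $\db$ has closed range on the Riemann sphere.
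\end{proof}

\begin{lemma}\label{lem:vanish}
\textup{(i)} If $Y$ is moderate and $D^*Y\equiv0$, then $Y_-\equiv0$.

\textup{(ii)} If $f$ is real and moderate and $Df\equiv0$, then $f\equiv0$.
\end{lemma}

\begin{proof}
Let $s$ be an approximately CR section of one of the bundles \eqref{eq:lines}, with only negative modes. For $k\ge1$, Lemma \ref{lem:mero} requires at least three zeros on each base, while the degree is at most two. So each fixed mode of $s$ is negligible.

Give the bundle a fixed metric in which the logarithmic frames on the ends are unitary. Its curvature is bounded and supported over compact parts of the bases. Integration by parts gives
\[
\|\nabla_{\ob}s\|^2\ge\langle i\nabla_0s,s\rangle-C\|s\|^2_{L^2(\text{compact parts})}.
\]
The first term on the right dominates $c\|s\|^2$, and it absorbs the last term on all but finitely many modes. Thus $s\equiv0$.

Apply this first to the quotient line bundle and then to the subbundle. It shows that approximately CR sections of $\Omega^1\otimes K$ and of the tangent bundle have negligible negative part. With Lemma \ref{lem:prolong}, this proves (i).

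In (ii) it gives $f_-\equiv0$, and so $f_+=\overline{f_-}\equiv0$. By Lemma \ref{lem:mero} with $k=0$, the vector field associated with $f_0$ is a constant multiple of $e_i$ on each piece, up to a negligible error. The constants are negligible because $e$ and $\tilde e$ are independent on a neck.
\end{proof}

\subsection{Extension to the domain}

\begin{proposition}\label{prop:extend}
Let $Y$ be moderate and $\Gamma$-invariant, with $S_0^*Y\equiv0$. Then there is a moderate section $X$ of $\Omega^1\otimes K$ on $\overline\Omega$ such that $\db X\equiv0$ and $X|_M\equiv X_Y$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:modes} and \ref{lem:vanish}, $Y\equiv Y_0+Y_+$.

\emph{The positive part.} At each point, $T$ generates a one-parameter group of rotations. Follow its complexification into $\Omega$ for imaginary time at most $\log^2n$. This gives a collar with moderate coordinates, since the rays diverge on short bands and could meet on the other bands only at a depth of order $L$.

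Extend each mode of $X_{Y_+}$ as the corresponding holomorphic monomial, with a coefficient that is constant along the rays. The $\db$ of this extension is negligible. All modes decay at a uniform exponential rate along the rays, so we may cut off at depth $\log^2n$.

\emph{The invariant part.} In the chart $(x,y_j)$ we have $\Omega^1\otimes K=K_U^2K_F\oplus K_UK_F^2$. Consider holomorphic sections on $U\times F$ that are bounded in logarithmic frames. Such a section is determined by its values $(a_{k,e},b_{k,e})$ at the nine corners, where $k$ is an end of $U$ and $e$ is an end of $F$. By the residue theorem, the only constraints are
\[
\sum_ea_{k,e}=0\ \text{ for each }k,\qquad\sum_kb_{k,e}=0\ \text{ for each }e .
\]
By Lemma \ref{lem:mero}, $X_{Y_0}$ is meromorphic on each piece and constant on each band, up to negligible errors. The constants give corner values. The first constraint holds because of $V_{k,j}$. The second holds at the end $y_j=1$ because of $H_j$.

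Now consider the annulus between the charts $j$ and $j+1$. Varying $\ell$ changes each gluing map by the flow of $y\partial_y$. By Stokes' theorem, $\langle Y,\kappa\rangle$ is therefore, up to a negligible error, a fixed nonzero multiple of the sum of $\sum_kb_{k,e}$ over the three annuli. The three sums are equal by $\Z_3$-invariance. The pairing is real by $\Z_2$-invariance, and its real part is negligible by hypothesis. So the second constraint holds at the remaining ends, up to a negligible error.

After a negligible correction of the corner values we obtain a holomorphic section in each of the three charts. In the middle of each annulus of $\Omega$, two of these sections agree up to exponentially small terms, because their corner values agree. Patching them gives the required extension of $X_{Y_0}$.
\end{proof}

\subsection{The approximate kernel of the Hessian}

\begin{proposition}\label{prop:kernel}
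Let $\dot z=(f,\eta)$ be real, moderate and $\Gamma$-invariant, with $\mathcal H_0\dot z\equiv0$. Then $\eta\equiv0$ and $f\equiv2\re f_-$, where $Df_-\equiv0$.
\end{proposition}

\begin{proof}
The variation $\partial_\eta$ is circle invariant on each piece. By Lemmas \ref{lem:B}(i) and \ref{lem:modes}, we have $\mathcal H_0(f_0,\eta)\equiv0$ and $D^*BDf_-\equiv0$. Proposition \ref{prop:approx}(c) gives $(f_0,\eta)\equiv0$. Put $\varphi=Df_-$. Lemma \ref{lem:vanish}(i) gives $B\varphi\equiv0$. It therefore suffices to prove that
\begin{equation}\label{eq:Bpos}
\re\langle B\varphi,\varphi\rangle\ge c\|\varphi\|^2_{S^2},
\end{equation}
where the norm is the Folland-Stein norm with two horizontal derivatives.

If $A_{11}=0$, $R=-1$ and $i\nabla_0\varphi=k\varphi$, then for compactly supported $\varphi$ formula \eqref{eq:B} gives
\begin{equation}\label{eq:Bsquares}
6\langle B\varphi,\varphi\rangle=\|\Box\varphi\|^2+(5k-1)\|\nabla_{\ob}\varphi\|^2+3k(2k-1)\|\varphi\|^2 .
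\end{equation}
On our negative modes $k\ge1-o(1)$, so the right side is comparable to $\|\varphi\|_{S^2}^2$. Outside the short bands, \eqref{eq:Bsquares} holds up to $o(1)\|\varphi\|^2_{S^2}$. This proves \eqref{eq:Bpos} for tensors supported there.

Next suppose that $\varphi$ is supported in the part $t,\tilde t\ge n^{1/3}$ of a short edge. Up to an error $o(1)\|\varphi\|_{S^2}^2$ we may replace the edge by \eqref{eq:sphere}. We treat each character separately. The pairing does not depend on the contact form, and both $\theta_i/c$ and $\tilde\theta/\tilde c$ are torsion free with $R=-1$ on the whole edge.

If both weights are negative, apply \eqref{eq:Bsquares} with each of these two forms. Each controls the norm on its own side, including the band. A mixed character occurs only on the side where its weight is negative, and we use the form of that side.

Finally, use a partition of unity $\sum\chi_j^2=1$ that varies where $n^{1/3}\le t\le n^{1/2}$ on the short edges. Its derivatives can be taken to be $O(1/\log n)$. The localization errors are then $o(1)\|\varphi\|^2_{S^2}$, and \eqref{eq:Bpos} follows.
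\end{proof}

\section{Uniform estimates for the linearized equation}\label{sec:linear}

In this section $\|\cdot\|_s$ denotes the ordinary Sobolev norm. We assume that $\|z\|_J\le n^{-J}$ for a sufficiently large $J$, and that $n$ is large. We write $\lesssim$ for an inequality up to a factor $n^C$, where $C$ may depend on $s$ but not on $n$ or $z$. The letter $r$ denotes a fixed large integer, independent of $s$.

By Lemma \ref{lem:embed}, the $M_z$ form a smooth family of hypersurfaces in $\C^2$. Hence $\kappa$ lies in the range of $D$. Also $\db_b$ has closed range and a compact canonical solution operator \cite{Ko}. By Lemma \ref{lem:prolong}, the same holds for $D$ and $S_z$.

\subsection{Regularity}
The characteristic set of $\db_b$ consists of two rays over each point. We call \emph{positive} the ray on which CR functions are singular.

\begin{lemma}\label{lem:micro}
Let $P$ be a differential operator on $M_z$ whose coefficients are moderate functions of a finite jet of $z$. Suppose that its leading part, of Heisenberg order $d$, is a product of factors $\nabla_{\ob}$ and $\Box+ci\nabla_0$ with $c\ge0$. Let $\Pi,\Pi'$ be microlocal cutoffs vanishing near the positive ray, with $\Pi'=1$ near the support of $\Pi$. Then, for $j\le d$ horizontal derivatives,
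\[
\|\Pi\nabla^jf\|_{s+(d-j)/2}\lesssim\|\Pi'Pf\|_s+(1+\|z\|_{s+r})\|f\|_{-12}.
\]
The number $J$ can be chosen independently of $s$.
\end{lemma}

\begin{proof}
This is the usual maximal estimate \cite{FS,Ko}, and we only need to track the constants. Modulo lower order terms, $\Box+ci\nabla_0$ is half the positive sub-Laplacian plus $(c+\frac12)i\nabla_0$. The operator $i\nabla_0$ is positive near the negative ray. So G\aa rding's inequality gives the maximal $L^2$ estimate for each factor, and hence for $P$, on each dyadic frequency block of the cone. Its constant is polynomial in $n$ and involves a fixed number of derivatives of $z$.

Commuting $P$ with the cutoff to a block of frequency $\mu$ lowers the Heisenberg order by one, and so gains a factor $\mu^{-1/2}$. Repeat this with slightly larger cutoffs until the norm $\|f\|_{-12}$ is reached. In each remainder, a coefficient of $P$ stands between two cutoffs with disjoint supports. Only the part of that coefficient with frequency at least $c_s\mu$ contributes. After summation over the blocks, the remainders are therefore $\lesssim(1+\|z\|_{s+r})\|f\|_{-12}$.
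\end{proof}

\begin{lemma}\label{lem:range}
Let $Y$ be in the range of $D$ on $M_z$. For every smooth section $X$ of $\Omega^1\otimes K$ on $\overline\Omega_z$, with $\theta^1$-component $X_{11}$ on $M_z$,
\begin{equation}\label{eq:horm}
|\langle X_{11},Y\rangle|\lesssim\|Y\|_1\,\|\db X\|_{L^2(\Omega_z)}.
\end{equation}
If $s\ge1$ and $J$ is large in terms of $s$, then
\begin{equation}\label{eq:regY}
\|Y\|_{s+1}\lesssim\|D^*Y\|_s+\|Y\|_0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose a function $\psi_0$ on $F$, invariant under $y\mapsto1/y$, that is $t+O(1)$ at the end $1$ and $O(t^{-2})$ at $0$ and $\infty$. We can arrange that $i\partial\db\psi_0$ is comparable to $(1+t)^{-4}$ times a cylindrical area form. Put $\psi_F=\sum_{j\in\Z}\psi_0(y_j)$.

The metric $|dy/y|^2=e^{-\psi_F}$ on $K_F$ and the hyperbolic metric on $K_U$ have semipositive curvature. On $\Omega_z$ they are comparable to the logarithmic metrics, up to powers of $n$. The function $(\psi_F+P_H)/n$ is bounded on $\Omega_z$, and its complex Hessian is at least $n^{-C}$.

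Apply H\"ormander's estimate \cite{H} for $(2,1)$-forms, first with values in $K_F$ and then with values in $K_U$. It gives a holomorphic section $X'$ with $\|X-X'\|\lesssim\|\db X\|$. By density we may take $X'$ smooth up to the boundary. Then $\langle X'_{11},Y\rangle=0$ by Lemma \ref{lem:prolong}. Extend $\bar YZ_1\otimes\theta^{\ob}$ to $\Omega_z$ and apply Stokes' theorem to its product with $X-X'$. This proves \eqref{eq:horm}.

Away from the positive ray, \eqref{eq:regY} follows from Lemma \ref{lem:micro}. Near that ray we argue locally. On a neighborhood of size $n^{-C}$, the hypersurface $M_z$ coincides with the boundary of a small domain $\Omega'\subset\Omega_z$ that is uniformly strictly convex in rescaled holomorphic coordinates. The Szeg\H{o} projection $\mathbf S$ of $\partial\Omega'$ is pseudolocal with uniform bounds \cite{BS}.

Let $\chi$ be a cutoff in this neighborhood, and let $f$ be supported well inside $\{\chi=1\}$. Then $\chi\mathbf Sf$ has an extension $X$ with $\|\db X\|\lesssim\|f\|_{-s-3}$. By \eqref{eq:horm}, the component of $\chi\bar YZ_1\otimes\theta^{\ob}$ in the cokernel of $\db_b$ is thus bounded in $H^{s+3}$ there.

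Solving $\db_b$ on $\partial\Omega'$ and using Lemma \ref{lem:prolong}(i), we can write locally $Y=Dv+Y'$, with $\|v\|_0+\|Y'\|_{s+2}\lesssim\|Y\|_1$. Apply the complex conjugate of Lemma \ref{lem:micro} to the equation $D^*Dv=D^*Y-D^*Y'$. This gives \eqref{eq:regY} with $\|Y\|_1$ on the right, and interpolation completes the proof.
\end{proof}

\subsection{An approximate inverse}
All tensors and pairs below are $\Gamma$-invariant.

\begin{lemma}\label{lem:closed}
\textup{(i)} For $Y$ in the range of $S_z$ we have $\|Y\|_0\lesssim\|S_z^*Y\|_0$.

\textup{(ii)} For $k\in\ker S_z$ and $0\le s\le8$ we have $\|k\|_{-s-4}\lesssim\|\re k\|_{-s}$.
\end{lemma}

\begin{proof}
(i) Suppose that this fails for every choice of $J$ and of the exponent $C$. Then there is a sequence $n\to\infty$ along which $z$ is negligible and $S_zS_z^*$ has a negligible nonzero eigenvalue. Let $Y$ be a corresponding unit eigenvector.

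Estimate \eqref{eq:regY} bounds $Y$ in terms of $D^*Y$. In turn $D^*Y$ is bounded in terms of $DD^*Y$, with a gain of one derivative, by Lemma \ref{lem:micro} for $DD^*$ and its conjugate for $D$. So $Y$ is moderate, and $S_0^*Y\equiv0$. Transfer the section $X$ of Proposition \ref{prop:extend} to $\Omega_z$ by a diffeomorphism negligibly close to the identity. Then \eqref{eq:horm} gives $\|Y\|_0^2\equiv0$, a contradiction.

(ii) The operator $\re D^*D$ on real functions is subelliptic \cite{CL2}. If it had a negligible eigenvalue along a sequence as in (i), the eigenfunction would be moderate, contradicting Lemma \ref{lem:vanish}(ii). So its inverse is polynomially bounded on $H^{s'}$ for $|s'|\le12$. For $k=(f_1+if_2,\eta)\in\ker S_z$ we have $\re D^*Df_2=-\im D^*(Df_1+\eta\kappa)$, and (ii) follows.
\end{proof}

\begin{proposition}\label{prop:newton}
For each smooth $z$ there is a smooth real $\dot z$ such that, for all $s\ge0$,
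\[
\|\dot z\|_0\lesssim\|G(z)\|_0,\qquad\|\dot z\|_s\lesssim1+\|z\|_{s+r},\qquad
\|G(z)+\mathcal H_z\dot z\|_0\lesssim\|G(z)\|_r\|\dot z\|_r .
\]
The number $J$ does not depend on $s$.
\end{proposition}

\begin{proof}
Let $\mathcal N=\re\ker S_z$, let $\mathcal V$ be its orthogonal complement among real pairs, and let $\mathbf P$ be the projection onto $\mathcal V$. The space $\mathcal V$ contains $G(z)$. By Lemma \ref{lem:closed}(i), each $\dot z\in\mathcal V$ has the form
\begin{equation}\label{eq:potential}
\dot z=S_z^*Y,\qquad\|Y\|_0\lesssim\|\dot z\|_0 .
\end{equation}

\emph{The component along $\mathcal N$.} Write $Q=Q'+Q''$, with $Q'$ in the range of $D$ and $D^*Q''=0$. By Lemma \ref{lem:closed}(i) and \eqref{eq:regY}, $Q'$ is controlled by $G(z)$ in any fixed Sobolev norm. The tensor $Q''$ comes from a holomorphic section on $\Omega_z\subset\C^2$ that is smooth up to the boundary. Extend this section smoothly and restrict it to $M_{z+\epsilon\dot z}$. We obtain tensors $Q''_\epsilon$ with $S^*_{z+\epsilon\dot z}Q''_\epsilon=O(\epsilon^2)$.

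Differentiating in $\epsilon$ shows that $\mathcal H_z\dot z-\dot S^*Q'$ lies in the range of $S_z^*$. Pairing with $\ker S_z$ and using Lemma \ref{lem:closed}(ii), we get
\begin{equation}\label{eq:quadratic}
\|(1-\mathbf P)\mathcal H_z\dot z\|_0\lesssim\|G(z)\|_r\|\dot z\|_r .
\end{equation}

\emph{Regularity.} Suppose that $\dot z\in\mathcal V$ and $\mathcal H_z\dot z=b+\re k$, where $k=(k_1,\eta_1)\in\ker S_z$. By Lemma \ref{lem:closed}(ii), $\|k\|_{-12}\lesssim\|\dot z\|_0+\|b\|_0$. We have $Dk_1=-\eta_1\kappa$, and Lemma \ref{lem:micro} applies to the conjugate equation $\bar D\bar k_1=-\eta_1\bar\kappa$. So $D\re k_1$ is controlled away from the positive ray.

Now substitute \eqref{eq:potential} and apply $D$ to the first component of the equation. By Lemma \ref{lem:B}, the resulting operator on $Y$ has the leading part of a multiple of $(DD^*)B(DD^*)$. Since $DD^*$ has leading part $\Box(\Box+i\nabla_0)$, Lemma \ref{lem:micro} controls $D^*Y$ away from the positive ray. But $D^*Y$ is real, so it is controlled everywhere. Thus
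\begin{equation}\label{eq:tame}
\|\dot z\|_{s+1}\lesssim\|b\|_s+(1+\|z\|_{s+r})(\|\dot z\|_0+\|b\|_0).
\end{equation}
The same argument with the identity in place of $\mathcal H_z$ shows that $\mathbf P$ preserves $C^\infty$. It follows that the symmetric operator $\mathbf P\mathcal H_z$ on $\mathcal V$ is essentially self-adjoint and has compact resolvent.

\emph{Invertibility.} Suppose that $\mathbf P\mathcal H_z$ has a negligible eigenvalue along a sequence on which $z$ is negligible. A unit eigenvector $\dot z$ is moderate by \eqref{eq:tame}, and $\mathcal H_0\dot z\equiv0$ by \eqref{eq:quadratic}. Proposition \ref{prop:kernel} and \eqref{eq:potential} then give
\[
1=\|\dot z\|_0^2\equiv2\re\langle S_z^*Y,(f_-,0)\rangle=2\re\langle Y,Df_-\rangle\equiv0,
\]
which is absurd. Hence $\mathbf P\mathcal H_z$ has a polynomially bounded inverse. Put $\dot z=-(\mathbf P\mathcal H_z)^{-1}G(z)$. The remaining two estimates follow from \eqref{eq:tame} and \eqref{eq:quadratic}.
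\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:product}]
We first show that $\|Q\|_0\ge n^{-C}$ on $M$ for some $C$. Otherwise $Q\equiv0$ along a sequence. By \eqref{eq:hartogs}, $\nabla^1R$ is then an approximately holomorphic vector field on each base, so it is negligible by Lemma \ref{lem:mero}. On the band of a neck this gives $\Phi'''\equiv0$ and $d\tilde R/d\tau\equiv0$. But there $\Phi''=\frac13+o(1)$, while $\Phi$ and $\Phi'$ are $o(1)$. By \eqref{eq:frames},
\[
\frac{d\tilde R}{d\tau}=-\tau\Phi'''+3\Phi''-\frac{6\Phi'}{\tau}+\frac{6\Phi}{\tau^2}=1+o(1),
\]
a contradiction.

We now solve $G(z)=0$. Enlarge $r$ so that $\|G(z)\|_s\lesssim1+\|z\|_{s+r}$, and so that the first two derivatives of $G$ are polynomially bounded from $H^r$ to $L^2$. Take $J\ge9r$, and put
\[
a=J+8,\qquad b=2r+2,\qquad s=2a+b+r .
\]
Let $t_0$ be a power of $n$ that is large compared with all the implied constants for this $s$, and put $t_{j+1}=t_j^{3/2}$. Let $\mathcal S_t$ be the usual smoothing operators, averaged over $\Gamma$. Define
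\[
z_0=0,\qquad z_{j+1}=z_j+\mathcal S_{t_j}\dot z_j,
\]
with $\dot z_j$ given by Proposition \ref{prop:newton}. We claim that
\begin{equation}\label{eq:induction}
\|G(z_j)\|_0\le t_j^{-a},\qquad1+\|z_j\|_{s+r}\le t_j^{b}.
\end{equation}

For $j=0$ and large $n$ this follows from Proposition \ref{prop:approx}(b). Suppose that it holds up to $j$. Then $\|z_{j+1}-z_j\|_J\lesssim t_j^{-8}$, so the iterates stay in the region $\|z\|_J\le n^{-J}$. Interpolating between $L^2$ and $H^{8r}$ gives $\|G(z_j)\|_r+\|\dot z_j\|_r\lesssim t_j^{-7a/8}$. Taylor's formula and Proposition \ref{prop:newton} now give
\[
\|G(z_{j+1})\|_0\lesssim t_j^{-7a/4}+t_j^{r-s+b},\qquad 1+\|z_{j+1}\|_{s+r}\lesssim t_j^{r+b}.
\]
This proves \eqref{eq:induction} for $j+1$.

Hence $z_j$ converges in $H^J$ to a zero $z$ of $G$. For any $s'$ we have $1+\|z_{j+1}\|_{s'+r}\le C_{n,s'}t_j^r(1+\|z_j\|_{s'+r})$, and so $\|z_j\|_{s'+r}=O(t_j^b)$ with the same exponent $b$. Interpolating with $\|z_{j+1}-z_j\|_0\lesssim t_j^{-a}$ shows that the convergence holds in $C^\infty$.

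Thus $M_z$ is smooth and obstruction flat. By choosing $t_0$ to be a larger power of $n$, we can make $\|z\|_J$ smaller than any given power of $1/n$. Then $Q$ does not vanish identically on $M_z$, so $M_z$ is not locally spherical. By Lemma \ref{lem:domain} it bounds a strictly pseudoconvex domain $\Omega_n\Subset U\times(E\setminus\{o\})$. The description of the boundary is immediate from the construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:embed}, a neighborhood of $\overline\Omega_n$ embeds holomorphically in $\C^2$. The twelve pieces form the JSJ decomposition of $\partial\Omega_n$, since their bases are hyperbolic and adjacent fibers do not match. The intersection numbers of the fibers are therefore topological invariants, and they determine $n$. By Fefferman's extension theorem \cite{F74}, no two of the domains $\Omega_n$ are biholomorphic.
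\end{proof}

\end{document}
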